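\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{geometry}
\usepackage{microtype}
\usepackage[unicode]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{fpsingconj}{$\Fp$-Singer Conjecture}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_{p}}
\newcommand{\Fq}{\mathbb{F}_{q}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fn}{\mathfrak n}

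\title[Mod $p$ homology growth in dimensions five and up]
{Mod $p$ homology growth of aspherical manifolds\\ in dimensions five and up}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For every prime $p$ and every $n\ge5$, we construct a closed aspherical $n$-manifold and a residual sequence of finite regular covers whose mod $p$ homology grows linearly above the middle dimension.
Thus the $\Fp$-Singer Conjecture fails in all these dimensions, even for $p=2$.
The homology comes from functions of low degree on varieties in characteristic $p$, and the manifolds come from codimension two thickenings of complexes of finite abelian groups.
\end{abstract}
\maketitle

We study how fast the mod $p$ homology of a closed aspherical manifold can grow in a tower of covers.
A \emph{chain} in a group $\Gamma$ will mean a decreasing sequence of normal subgroups $\Gamma_k$ of finite index with trivial intersection.
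The growth along a chain is measured by
\[
	b^{(2)}_i(\Gamma;\Fp):=\limsup_k\frac{b_i(\Gamma_k;\Fp)}{[\Gamma:\Gamma_k]}.
\]
With rational coefficients one would get the $L^2$-Betti numbers, and Singer's conjecture about those has the following mod $p$ counterpart \cite{aos1}.

\begin{fpsingconj}
If $M$ is a closed aspherical $n$-manifold and $i\ne n/2$, then $b_i^{(2)}(\pi_1M;\Fp)=0$ along any chain in $\pi_1M$.
\end{fpsingconj}

Avramidi, Okun and Schreve \cite[Theorem 4]{aos1} disproved this for odd $p$, in odd dimensions $\ge7$ and even dimensions $\ge14$.
They later made the examples explicit \cite{aos3} and found some with hyperbolic fundamental group \cite{aos2}.
Li, Ma and Zheng \cite{lmz} extended the hyperbolic examples to all odd dimensions $\ge7$, for almost all $p$.
All of this work rests on van Kampen's embedding theory, which accounts for two restrictions.
The prime has to be odd because van Kampen's obstruction has order two.
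The dimension has to be at least seven because the theory breaks down in codimension two, and it does break down for the complexes in question \cite{an}.
We remove the first restriction, lower the dimension to five, and fill in the missing even dimensions.

\begin{theorem}\label{main}
For every prime $p$, the $\Fp$-Singer Conjecture fails in every dimension $n\ge5$.
More precisely, there are a closed aspherical $n$-manifold $M$ and a chain in $\pi_1M$ for which
\[
	b^{(2)}_{\lfloor n/2\rfloor+1}(\pi_1M;\Fp)>0.
\]
\end{theorem}

Reflection groups and products with surfaces reduce this to the following statement about manifolds with boundary.

\begin{theorem}\label{compact}
Let $p$ be a prime and let $d=3$ or $4$.
There are a compact aspherical PL manifold of dimension $d+2$, a chain $G_k$ in its fundamental group $G$, and $\epsilon>0$, such that $b_d(G_k;\Fp)\ge\epsilon[G:G_k]$ for all $k$.
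\end{theorem}

The chains are built for the purpose.
The earlier examples have linear growth in all finite covers, and we do not claim this for ours.
The distinction matters at the prime $2$: Choi \cite{choi} proved that if $\pi_1M$ virtually embeds in a right-angled Artin group, then the infimum of the normalized mod $2$ Betti numbers over all finite covers is zero away from the middle dimension.

The construction goes as follows.
We glue copies of a $d$-manifold with corners, $q$ at a time along each facet, to get a contractible complex.
A $d$-cycle is then a function on the set of copies that sums to zero around each facet.
We use so many facets that there are far more equations than unknowns.
Nevertheless, Section \ref{s:chains} produces finite quotients in which a definite fraction of the unknowns remain free.
Having no need to count equations, we can add facets to make the complex easier to thicken, and we do this in two ways.
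First, we force the cycles to have low degree on certain finite abelian subgroups (Section \ref{s:lines}).
Products of cycles then sum to zero over these subgroups, and the obstructions of van Kampen type cancel, even for $p=2$.
Second, we arrange for a surplus of $2$-cells, which absorbs the nonabelian obstructions peculiar to codimension two (Sections \ref{s:five} and \ref{s:six}).

Several ingredients have precedents.
Solving an overdetermined sparse system by polynomials is an idea from coding theory; see Dinur--Liu--Zhang \cite{dlz} and Kopparty--Tamo \cite{kt}.
Section \ref{s:lines} is close in spirit to the lifted codes of Guo--Kopparty--Sudan \cite{gks}.
The varieties in Section \ref{s:chains} are unipotent analogues of those of Deligne and Lusztig \cite{dl}, and separating points by iterating the Cartier operator is a standard technique, for which see \cite{ms}.
The surgery is that of Wall's $\pi$-$\pi$ theorem \cite{wall}, and the passage to closed manifolds follows Davis \cite{davis} and the cutting arguments of \cite{os,aos2}.

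The conjecture is true for $n\le2$, and we have not been able to decide the two dimensions that are left.

\begin{question}
Does the $\Fp$-Singer Conjecture hold in dimensions $3$ and $4$?
\end{question}

\section{Chains in graph products}\label{s:chains}

Fix a prime $p$ and integers $w\ge2$ and $f_1\ge1$.
Put
\[
	f_0=wf_1,\qquad f=wf_0,\qquad h=p^{f_0},\qquad q=h^w=p^f.
\]
The set $\cE=\{a_0+a_1f_0\mid 0\le a_0<f_0-f_1,\ 0\le a_1<w-1\}$ contains $0$ and has at least $(1-2/w)f$ elements.
Call a polynomial $\phi(x)=\sum_{a\in\cE}c_ax^{p^a}$ over $\Fq$ \emph{admissible}.
Such a $\phi$ has degree less than $q/h$, and the reduction of each power $\phi^{h^j}$ modulo $x^q-x$ has degree at most $q/p^{f_1+1}$.

Let $\cG$ be a finite graph.
The graph product $\hat\Gamma$ is generated by a copy $\{u_a(x)\}$ of the additive group $\Fq$ for each vertex $a$, with the copies at adjacent vertices commuting.
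A \emph{line} in $\hat\Gamma$ is the image of an injective homomorphism $x\mapsto\prod_au_a(\phi_a(x))$ from $\Fq$, where $a$ runs over a clique and the $\phi_a$ are admissible.

We say that $\cG$ has \emph{complexity at most $\Delta$} if two conditions hold.
First, it has a proper coloring $c$ with $\Delta$ colors.
Second, there are nonzero rows $\lambda_a$ and columns $v_a$ of length $\Delta$, over an extension of $\Fp$ of degree at most $\Delta$, such that $\lambda_av_{a'}=0$ exactly when $a$ and $a'$ are equal or adjacent.

\begin{proposition}\label{chain}
Suppose $\cG$ has complexity at most $\Delta$, where $10w^2\Delta^{4w}<p^{f_1}$.
Then there are $\epsilon>0$ and homomorphisms $\hat\Gamma\to P_k$ to finite groups, whose kernels form a chain, with the following property.
The functions $\varphi:P_k\to\Fp$ satisfying
\[
	\sum_{y\in H}\varphi(\gamma y)=0\qquad\text{for all }\gamma\in P_k\text{ and all lines }H
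\]
form a space of dimension at least $\epsilon|P_k|$.
\end{proposition}

We begin by defining $P_k$.
Let $t_1,\dots,t_\Delta$ be noncommuting variables, and let $R=\bigoplus_{\ell\ge1}R_\ell$ be the graded $\Fp$-algebra generated by the matrices $e_a=v_a\lambda_at_{c(a)}$.
Then $\dim R_\ell\le\Delta^{4\ell}$, and $e_ae_{a'}=0$ if $a,a'$ are equal or adjacent.
Using matrix units indexed by $\Z/w$, form the nilpotent algebra
\[
	\fA=\bigoplus_{\ell=1}^k\ \bigoplus_{j\in\Z/w}R_\ell E_{j,j+\ell},
\]
in which products of degree greater than $k$ are zero.
We regard $1+\fA$ as an algebraic group over $\Bbbk=\overline{\mathbb F}_p$, with coordinates given by bases of the $R_\ell$.
It has an endomorphism $\Fr$ which raises all coordinates to the power $h$ and replaces $E_{j,j'}$ by $E_{j+1,j'+1}$.
Let $P_k$ be the group of fixed points of $\Fr$.
Their coordinates lie in $\Fq$.
The formula
\[
	u_a(x)\longmapsto1+\sum_{j\in\Z/w}x^{h^j}e_aE_{j,j+1}
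\]
defines homomorphisms $\hat\Gamma\to P_k$ with decreasing kernels.

\begin{lemma}\label{faithful}
These kernels have trivial intersection.
\end{lemma}
\begin{proof}
Expand the image of a reduced word $u_{a_1}(x_1)u_{a_2}(x_2)\cdots$.
The nonzero terms come from those subsequences in which consecutive vertices are distinct and nonadjacent; call these \emph{threads}.
Let the level of a position be the length of the longest thread ending there.
Because the word is reduced, two positions of the same level carry adjacent vertices, and so have different colors.
The $i$-th position of a thread of maximal length has level $i$.
Such a thread is therefore determined by its sequence of colors, which can be read from its monomial in the $t_c$.
So its term is not cancelled, and it survives for large $k$.
\end{proof}

Let $\fn\subset\fA$ be the subalgebra generated by the $e_aE_{j,j+1}$ with $j\ne1$.
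It vanishes in degrees $\ge w$, so $r=\dim\fn\le w^2\Delta^{4w}$ for every $k$.
Killing the generators with $j=1$ gives a retraction of algebras $\pi:\fA\to\fn$.
Set
\[
	S=\{g\in1+\fA\mid g^{-1}\Fr(g)\in1+\fn\}.
\]
This contains $P_k$ and is invariant under left multiplication by it.
The point of the next lemma is that the degree bound does not depend on $k$.

\begin{lemma}\label{interpolate}
Every function $P_k\cap\ker\pi\to\Fp$ extends to a regular function $\varphi$ on $S$ with the following property.
If $g\in S(\Bbbk[x])$, and the coordinates of $g$ and $g^{-1}$ have degree at most $\delta$, then $\deg\varphi(g)\le(10r+1)\delta$.
\end{lemma}
\begin{proof}
Let $y=(y_1,\dots,y_r)$ be the coordinates of $\pi(g)-1$.
The condition defining $S$ can be written as
\begin{equation}\label{lang}
	g=\Fr(g)\,\pi(\Fr g)^{-1}\pi(g).
\end{equation}
This expresses each of the other coordinates of $g$ as a polynomial in $y$ and in $h$-th powers.
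By the Jacobian criterion, $y:S\to\mathbb A^r$ is \'etale.
Hence, for each $e$, the monomials $y^\beta$ with $0\le\beta_i<p^e$ form a basis of the coordinate ring of $S$ over its subring of $p^e$-th powers.

Choose any polynomial $\varphi_0$ with the prescribed values, and then choose $p^e\ge\deg\varphi_0$.
Define $\varphi$ by letting $\varphi^{p^e}$ be the coefficient of the basis element $1$ in $\varphi_0$.
Since $y=0$ on $\ker\pi$, the function $\varphi$ also has the prescribed values.
In terms of Hasse derivatives with respect to $y$,
\begin{equation}\label{taylor}
	\varphi^{p^e}=\sum_{0\le\beta_i<p^e}(-y)^\beta\,\partial^{(\beta)}\varphi_0.
\end{equation}
Indeed, the operator on the right is linear over $p^e$-th powers and kills the basis monomials other than $1$.

Now let $g$ be as in the statement.
Since $y$ is \'etale, there is a unique $g(t)\in S(\Bbbk[x][[t]])$ with $g(0)=g$ and $\pi(g(t))=\pi(g)+t$, where $t$ is a formal element of $\fn$ with $r$ coordinates.
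The value $\partial^{(\beta)}\varphi_0(g)$ is the coefficient of $t^\beta$ in $\varphi_0(g(t))$.
Write $g(t)=zg$ and $g'=g\pi(g)^{-1}$.
Then \eqref{lang} becomes
\[
	z=\Fr(z)\,g'\,\bigl[\pi(\Fr z)^{-1}\,(1+t\,\pi(g)^{-1})\bigr]\,g'^{-1}.
\]
Give $x$ weight $1$ and the coordinates of $t$ weight $-9\delta$.
We claim that all monomials in $z-1$ have weight at most $-4\delta$.
If this holds modulo $(t)^j$, then modulo $(t)^{j+1}$ both $\Fr(z)$ and the bracket differ from $1$ by terms of weight at most $-8\delta$.
Conjugation by $g'$ adds at most $4\delta$, so the claim follows by induction on $j$.

Consequently $g(t)$ has weight at most $\delta$, and $\deg\partial^{(\beta)}\varphi_0(g)\le\delta\deg\varphi_0+9\delta|\beta|$.
Now \eqref{taylor} gives $p^e\deg\varphi(g)\le\delta\deg\varphi_0+10\delta rp^e$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{chain}]
Consider a line given by polynomials $\phi_a$.
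For $0\le j<w$, let $\phi_{a,j}$ be the reduction of $\phi_a^{h^j}$ modulo $x^q-x$, and put
\[
	g(x)=1+\sum_{a,j}\phi_{a,j}(x)e_aE_{j,j+1}.
\]
For $x\in\Fq$ this parametrizes the image of the line.
All products of the $e_a$ involved are zero, so $g^{-1}=2-g$ and
\[
	g^{-1}\Fr(g)=1+\sum_{a,j}(\phi_{a,j-1}^h-\phi_{a,j})e_aE_{j,j+1}.
\]
The terms with $j=1$ vanish because $\deg\phi_a<q/h$.
Hence $\gamma g(x)\in S(\Bbbk[x])$ for all $\gamma\in P_k$, and we may take $\delta=q/p^{f_1+1}$ in Lemma \ref{interpolate}.
For each function $\varphi$ provided by that lemma, $\varphi(\gamma g(x))$ has degree at most $q/p<q-1$, so its sum over $\Fq$ is zero.
This gives $|P_k\cap\ker\pi|\ge q^{-r}|P_k|$ independent solutions over $\Bbbk$.
The equations are defined over $\Fp$, so there are as many over $\Fp$.
\end{proof}

\section{A finite abelian group with many lines}\label{s:lines}

From now on $w$ is a large constant depending on $p$, and $f_1$ is sufficiently large.
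The symbols $O(\cdot)$ and $o(\cdot)$ refer to $f_1\to\infty$.

Let $m=wf$ and $U=\Fq^{m+1}$, with coordinates $u_0,\dots,u_m$.
Its rank over $\Fp$ is $\varrho=(m+1)f$.
Let $\Phi$ consist of $0$ and the maps $x\mapsto\zeta x^{p^a}$, where $a\in\cE$ and $\zeta$ runs over a fixed basis of $\Fq$ over $\Fp$.
Let $\cH$ be the family of subgroups of the two forms
\begin{gather*}
	\{(x,\phi_1(x),\dots,\phi_m(x))\mid x\in\Fq\},\qquad\phi_i\in\Phi,\\
	\{(c_0x,\dots,c_mx)\mid x\in\Fq\},\qquad 0\ne c\in\Fp^{m+1}.
\end{gather*}
Let $\cA$ be the set of nonzero maps $U\to\Fq$ of the form $u_i-\phi(u_0)$ with $\phi\in\Phi$, or $u_i-cu_j$ with $c\in\Fp$.
Note that
\[
	|\cA|=f^{O(1)},\qquad\log|U|=f^{O(1)},\qquad q\,|\cH|=|U|^{o(1)}.
\]
The maps in $\cA$ embed $U$ in $\hat U=\Fq^{\cA}$, the graph product on a clique, and each $H\in\cH$ becomes a line there.
Let $\hat H$ be the smallest coordinate subspace of $\hat U$ containing $H$.
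Since $H$ is the common kernel of some members of $\cA$, we have
\begin{equation}\label{flat}
	U\cap\hat H=H.
\end{equation}

Write $[H]$ for the sum of the elements of a finite group $H$.
Let $J\subset\Z U$ be the ideal generated by the $[H]$ with $H\in\cH$, let $\Lambda=\Z U/J$, and let $I$ be the augmentation ideal.

\begin{lemma}\label{small}
There is $s\le\varrho/1000$ such that $p^s\Lambda=0$ and $I^s\Lambda=0$.
\end{lemma}
\begin{proof}
Let $U_0=\Fq^{f+1}$ be spanned by the first $f+1$ coordinates.
Any $f+1$ characters of $\Fq$ are dependent over $\Fp$, so each character $\chi$ of $U_0$ is trivial on some $H\in\cH$ contained in $U_0$.
Thus $\sum_{u\in U_0}\chi(u)u$ is a combination of translates of $[H]$ whose coefficients are $p$-th roots of unity.
Sum over $\chi$ and take the coefficient of $1$ in the usual basis of the cyclotomic integers.
We find that
\begin{equation}\label{torsion}
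	|U_0|=p^{f(f+1)}\text{ is a signed sum of at most $|U_0|^2$ elements }u[H].
\end{equation}
In particular, $\Lambda$ is a finite $p$-group.

Next we work modulo $p$.
The graded ring of $\Bbbk U$ for the $I$-adic filtration is $\Bbbk[z_{i,j}]/(z_{i,j}^p)$, where $0\le i\le m$, $j\in\Z/f$, and $u-1$ has leading form $\sum u_i^{p^j}z_{i,j}$.
Suppose $H$ is given by $\phi_i=\zeta_ix^{p^{a_i}}$ for $i$ in a set $D$, and $\phi_i=0$ for other $i$.
Up to a scalar, the leading form of $[H]$ is
\[
	\prod_{j\in\Z/f}\Bigl(z_{0,j}+\sum_{i\in D}\zeta_i^{p^{j-a_i}}z_{i,j-a_i}\Bigr)^{p-1}.
\]
Take $|D|=(p-1)f$.
The alternating sum of these forms over the subsets of $D$ is $(p-1)!^f$ times
\[
	\sum_\theta\ \prod_{i\in D}\zeta_i^{p^{\theta(i)-a_i}}z_{i,\theta(i)-a_i},
\]
where $\theta$ runs over the maps $D\to\Z/f$ with all fibers of size $p-1$.
The $\zeta_i$ range independently over a basis, and the matrix $(\zeta^{p^j})$ of a basis is invertible.
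So each monomial $\prod_{i\in D}z_{i,\theta(i)-a_i}$ lies in the ideal generated by the leading forms of the $[H]$.

Given a monomial, call an index $i\ge1$ \emph{heavy} if more than $2f/w$ of the variables $z_{i,j}$ occur in it.
For a heavy index and any value of $\theta(i)$, there is $a_i\in\cE$ such that $z_{i,\theta(i)-a_i}$ occurs.
Hence a monomial outside the ideal has fewer than $(p-1)f$ heavy indices, and its degree is at most $s_0=(p-1)(pf^2+2mf/w)$.

Finally, filter $\Z U$ by giving $I$ weight $1$ and $p$ weight $p-1$.
For a cyclic subgroup we have $[\langle u\rangle]\equiv(u-1)^{p-1}$ modulo $p$, and $(u-1)^p\in pI$.
So each $[H]$ has weight $(p-1)f$, and modulo the class of $p$ the graded ring of $\Lambda$ satisfies all the relations used above.
It is therefore generated, over the class of $p$, by elements of weight at most $s_0$.
By \eqref{torsion}, it vanishes in weights $\ge s=s_0+(p-1)f(f+1)+1$.
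The filtration of $\Lambda$ is separated because $\Lambda$ and $U$ are finite $p$-groups, so $p^s\Lambda=I^s\Lambda=0$.
Since $f^2\le\varrho/w$, we have $s\le\varrho/1000$ for large $w$.
\end{proof}

A map between abelian groups has \emph{degree at most $j$} if all its differences of order $j+1$ vanish.
The degree of a composition is at most the product of the degrees \cite{am}.

\begin{corollary}\label{sums}
\leavevmode
\begin{enumerate}
	\item If $\Psi$ is a map of degree at most $4$ from $\Lambda$ to an abelian group and $\Psi(0)=0$, then $\sum_{y\in U}\Psi(y)=0$.
	\item In $\Z U\otimes\Z U$, the element $\sum_{y\in U}y\otimes y$ is a signed sum of $|U|^{O(1)}$ terms of the forms $u[H]\otimes u'$ and $u'\otimes u[H]$, with $u,u'\in U$ and $H\in\cH$.
	\item The abelian group $\Lambda$ is generated by a subset of $U$ of size at most $|U|^{1/26}$.
\end{enumerate}
\end{corollary}
\begin{proof}
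(1) The map $U\to\Lambda$ has degree less than $s$, so $\Psi|_U$ has degree at most $4s$.
The augmentation ideal $I'$ of the group ring of $(\Lambda,+)$ satisfies $p^sI'\subset I'^2$, so $p^{4s}\Psi=0$.
On the other hand, $[U]\in\sum_ip^iI^{(p-1)(\varrho-i)}$.
Since $\varrho>8s$, each summand annihilates $\Psi|_U$.

(2) Apply (1) to $\Psi(\lambda)=\lambda\otimes\lambda$.
This writes our element as an integer combination of the indicated terms, of which there are $|U|^{O(1)}$.
Reduce the coefficients modulo $|U_0|$, and express the error using \eqref{torsion}.

(3) Products of fewer than $s$ elements of a basis of $U$ generate $\Z U/I^s$, and there are at most $\binom{\varrho+s}{s}\le2^{\varrho/26}$ of them.
\end{proof}

\section{Complexes of abelian groups}\label{s:groups}

Let $d=3$ or $4$.
We will place a line on each facet of $D^{d-1}\times S^1$ and a copy of $U$ on each face of higher codimension.
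We want every line of every copy of $U$ to appear on some facet.
This forces us to use each copy many times, and we first decide where.

Let $\tilde L$ be the barycentric subdivision of a periodic smooth triangulation of $S^{d-2}\times\R$.
Call two distinct simplices \emph{adjacent} if their union is a simplex.
After lengthening the period, we can color the simplices periodically with colors $1,\dots,K$ so that adjacent simplices have different colors and every color appears on a vertex.
When $d=3$, we use two more colors, each on a single orbit of vertices.
We require that these orbits $S_1,S_2$ be far apart, and that no color appear next to both.
All this is possible because adjacency has bounded valence: take $K$ large, prescribe the required colors, and extend greedily.

Let $\tau_1,\tau_2,\dots$ represent the orbits of simplices.
Give the $a$-th translate of $\tau_j$ the \emph{height} $a+4^jC$, where $C$ is a large constant.
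Choose distinct primes $\mu_0,\dots,\mu_K$ such that $|\cH|\le\mu_c=O(|\cH|)$ for $c\ge1$, and such that $\mu_0$ exceeds three times any difference of heights of adjacent simplices.
If $d=4$ we take $\mu_0=O(1)$.
If $d=3$ we will fix $\mu_0=|U|^{O(1)}$ in Section \ref{s:five}, and we put $\mu_c=1$ for the two extra colors.
Let $\nu=\mu_0\cdots\mu_K$, and let $L$ be the quotient of $\tilde L$ by $\nu$ periods.
It is a flag complex with $O(\nu)$ simplices.

A simplex $\tau$ of $L$ of color $c$ receives the \emph{label}
\[
	\kappa(\tau)=\bigl(c,\ \hgt(\tau)\bmod\nu/\mu_c\bigr).
\]
For each label $i$, take a copy $U^i\subset\hat U^i$ of $U\subset\hat U$.
If $\tau$ is not a vertex, put $U_\tau=U^{\kappa(\tau)}$ and $\hat U_\tau=\hat U^{\kappa(\tau)}$.
If $b$ is a vertex of color $c$, let $U_b\subset U^{\kappa(b)}$ be the member of $\cH$ assigned to $\hgt(b)\bmod\mu_c$ by a fixed map $\Z/\mu_c\to\cH$, and let $\hat U_b$ be its coordinate subspace.
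We take these maps to be onto for $1\le c\le K$.
Thus
\begin{equation}\label{alllines}
	\text{if $\tau$ is not a vertex, each member of $\cH$ in $U_\tau$ equals $U_b$ for some vertex $b$.}
\end{equation}

\begin{lemma}\label{labels}
A pair of labels is carried by at most one pair of adjacent simplices.
If each two of three labels are so carried, then the three are carried by pairwise adjacent simplices.
\end{lemma}
\begin{proof}
Labels determine heights modulo $\mu_0$, and so they determine the difference of heights of an adjacent pair.
A sum of at most three powers of $4$ determines its terms.
Hence this difference determines the pair up to translation.
The two colors are distinct, so the two labels together determine the translation modulo $\nu$.

Given three labels as in the statement, the three differences of heights add up to zero.
The colors are distinct, so comparing powers of $4$ shows that the two simplices carrying each label lie in the same orbit.
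Suitable translates of the three pairs therefore close up to a triangle.
Move the triangle so that it carries the first two labels.
It then carries the third, which is determined by the first two and the differences of heights.
\end{proof}

Let $\Gamma$ be generated by the $U^i$, subject to $[U_\tau,U_{\tau'}]=1$ for adjacent $\tau,\tau'$.
Define $\hat\Gamma$ in the same way with hats.
Then $\hat\Gamma$ is a graph product of copies of $\Fq$ over a graph $\cG$ with vertices $(i,\alpha)$, $\alpha\in\cA$.

\begin{lemma}\label{complexity}
The graph $\cG$ has complexity $f^{O(1)}$.
\end{lemma}
\begin{proof}
Sort the vertices $(i,\alpha)$ into classes according to $\alpha$ and the color of $i$.
This is a proper coloring with $f^{O(1)}$ classes.
We claim that between any two classes, the relation of being equal or adjacent is a union of $O(1)$ relations of the form $\xi(i)=\xi'(i')$, where $\xi,\xi'$ take at most $\nu+2$ values.

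If the colors agree, the relation is $i=i'$.
Suppose they are $c\ne c'$, and fix an orbit of adjacent pairs with these colors.
The labels $i,i'$ are carried by a pair $\tau,\tau'$ in this orbit exactly when a congruence modulo $\nu/\mu_c\mu_{c'}$ holds.
In that case $\hgt(\tau)\bmod\mu_c$ is determined by $i'$, so whether $\alpha$ is a coordinate of $\hat U_\tau$ depends only on $i'$.
Similarly, the corresponding condition on $\alpha'$ depends only on $i$.
Let $\xi,\xi'$ be the two sides of the congruence, replaced by distinct dummy values when these conditions fail.
This proves the claim.

Regard the values as elements of a field of degree $O(\log\nu)$ over $\Fp$.
The products of the differences $\xi(i)-\xi'(i')$ form a matrix with the required zeros, and each of its blocks has rank $O(1)$.
Factor this matrix into rows and columns, and add two coordinates to make them all nonzero.
\end{proof}

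Put $\bar\Gamma=\prod_iU^i$, and let $G$ be the kernel of $\Gamma\to\bar\Gamma$.
Inside the bar construction $B\bar\Gamma$, let $\cB$ be the union of the $BU^i$ and of the $B(\prod_{\tau\in\rho}U_\tau)$, where $\rho$ runs over the sets of pairwise adjacent simplices.
Then $\pi_1\cB=\Gamma$.

\begin{lemma}\label{aspherical}
The space $\cB$ is aspherical, and $\Gamma\to\hat\Gamma$ is injective.
\end{lemma}
\begin{proof}
We add the labels one at a time, ignoring simplices whose labels have not yet been added.
Let $\cB'$ and $\Gamma'\subset\hat\Gamma'$ be what we have before adding $i$.
For each $\tau$ with label $i$, let $F_\tau$ be the graph product of the groups $U_{\tau'}$ with $\tau'$ adjacent to $\tau$.
Let $\mathcal L_\tau\subset\cB'$ be the corresponding polyhedral product, which is a classifying space for $F_\tau$ \cite{davis2}.
By Lemma \ref{labels}, the labels of all these $\tau'$ are distinct, even as $\tau$ varies.
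So the new space is the union of $\cB'$ and
\[
	\mathcal S=BU^i\cup\bigcup_\tau\,(BU_\tau\times\mathcal L_\tau)
\]
along $\bigvee_\tau\mathcal L_\tau$.
Put $F=\ast_\tau F_\tau$ and $\Sigma=\pi_1\mathcal S$, and define $\hat F$ and $\hat\Sigma$ similarly.

The space $\mathcal S$ is a tree of aspherical spaces, so it is aspherical.
By \eqref{flat} and normal forms, $F\subset\hat F$ and $\Sigma\subset\hat\Sigma$.
Killing $\hat U^i$ gives a retraction $\hat\Sigma\to\hat F$ that takes $\Sigma$ to $F$.

There is also a retraction $\hat\Gamma'\to\hat F$ that takes $\Gamma'$ to $F$.
For each $\tau'$ as above, \eqref{flat} lets us choose a linear retraction $\hat U^{\kappa(\tau')}\to\hat U_{\tau'}$ taking $U^{\kappa(\tau')}$ to $U_{\tau'}$.
We kill the groups of all other labels.
This respects the relations, by the second part of Lemma \ref{labels}.

It follows that $F$ injects into both $\Gamma'$ and $\Sigma$, so the union is aspherical.
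It also follows that $\Gamma'\cap\hat F=F=\Sigma\cap\hat F$, so $\Gamma'\ast_F\Sigma$ injects into $\hat\Gamma'\ast_{\hat F}\hat\Sigma$.
\end{proof}

We now give a $d$-dimensional model.
Let $Q=D^{d-1}\times S^1$.
The cells $Q_\tau\subset\partial Q$ dual to the simplices of $L$ make it a manifold with corners, with a facet $Q_b$ for each vertex $b$.
For each label $i$, attach to $Q$ a star with center $x_i$ and with one edge ending in the interior of $Q_\tau$ for each $\tau$ labeled $i$.
Attach $2$-cells to get a complex $Q'$ which deformation retracts to $Q$.
Then attach one more $2$-cell, along a generator $\eta$ of $\pi_1Q$, to get a contractible complex $Q''$.

Assign a finite group $K_x$ to each $x\in Q''$.
It is $\prod_{x\in Q_\tau}U_\tau$ for $x\in Q$, it is $U_\tau$ on the open edge ending in $Q_\tau$, it is $U^i$ at $x_i$, and it is trivial on the open $2$-cells.
Let
\[
	X=(\Gamma\times Q'')/\!\sim,\qquad(\gamma,x)\sim(\gamma y,x)\text{ for }y\in K_x,
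\]
and let $X'\subset X$ be the union of the translates of $Q'$.
We call the translates $\gamma Q$ \emph{chambers}.
Each $K_x$ injects into $\bar\Gamma$, so $G$ acts freely and cocompactly on $X$.

\begin{proposition}\label{growth}
The complex $X$ is contractible, and $G$ has a chain $G_k$ with $b_d(G_k;\Fp)\ge\epsilon[G:G_k]$ for some $\epsilon>0$.
\end{proposition}
\begin{proof}
For any subgroup $H\subset\bar\Gamma$, the set $\{x\in Q''\mid H\subset K_x\}$ is empty or contractible.
Indeed, it is $Q''$ if $H$ is trivial.
It is a star with disjoint faces at its ends if $H$ involves one label.
Otherwise it is empty or a face, by Lemma \ref{labels}.
So $X/G$ is homotopy equivalent to the nerve of its cover by copies of $Q''$.
The simplices of this nerve are the subsets of $\bar\Gamma$ lying in a coset of some $K_x$, and so the nerve is homotopy equivalent to the $\bar\Gamma$-cover of $\cB$.
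Thus $X$ is contractible by Lemma \ref{aspherical}.

By Lemma \ref{complexity}, Proposition \ref{chain} applies to $\hat\Gamma$ once $f_1$ is large.
Let $\Gamma_k$ be the kernel of $\Gamma\to P_k$ and let $G_k=G\cap\Gamma_k$.
The equations for the lines $U_b$ split over the cosets of $\Gamma/\Gamma_k$ in $P_k$.
So there are at least $\epsilon[\Gamma:\Gamma_k]\ge\epsilon[G:G_k]$ independent functions $\varphi$ on $\Gamma/\Gamma_k$ that sum to zero on every coset $\gamma U_b$.
For each of them, $\sum\varphi(\gamma)\,\gamma Q$ is a cycle of top dimension in $X/G_k$.
\end{proof}

When $d=3$ we need a variant.
Declare in addition that every vertex $b\in S_1$ is adjacent to every vertex $b'\in S_2$, and write $\Gamma^+$ and $G^+$ for the resulting groups.
Each of the labels involved is carried by a single vertex, and no label is adjacent to both $\kappa(b)$ and $\kappa(b')$.
So Lemmas \ref{labels}--\ref{aspherical} remain true.
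Choose disjoint arcs through the interior of $Q$, one from $Q_b$ to $Q_{b'}$ for each of the $\nu^2$ new pairs.
Assign the groups $U_b$ and $U_{b'}$ to the two halves of an arc, and their product to its midpoint.
The proof of Proposition \ref{growth} now applies to $G^+$.

The copies of one such arc in $X/G$ form disjoint complete bipartite graphs $K_{q,q}$, which we call \emph{grids}.
The new identifications collapse each grid to a tree.
So we have shown:
\begin{equation}\label{grids}
	\text{coning off all the grids in $X/G$ gives a classifying space for $G^+$.}
\end{equation}

\section{Proof of Theorem \ref{compact} in dimension five}\label{s:five}

Let $d=3$.
We will show that $G^+$ is the fundamental group of a compact aspherical $5$-manifold.
We first thicken $X/G$ at the cost of a controlled number of extra $2$-spheres, and then use one grid to remove each sphere.

Let $X_0$ be obtained from $\bar\Gamma\times Q$ by gluing only with the groups $U_b$ along the facets.
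Up to homotopy, $X/G$ is obtained from $X_0$ by attaching cells of dimension at most $2$.
For each vertex $b$ of $L$, choose
\begin{itemize}
	\item a retraction $\chi_b:\bar\Gamma\to U^{\kappa(b)}\to U_b$;
	\item an injection $\iota_b$ of $U_b$ into a straight line in $\R^2$, with different directions for different $b$;
	\item a PL function $t_b$ on $Q$, supported near $Q_b$, which is the collar coordinate close to $Q_b$.
\end{itemize}
Regard $Q$ as a solid torus in $\R^3$, and define
\[
	\psi:X_0\to\R^3\times\R^2,\qquad\psi(\gamma,x)=\Bigl(x,\ \sum_bt_b(x)\,\iota_b\chi_b(\gamma)\Bigr).
\]
Any two of the directions are independent, so $\psi$ is a local embedding except at the corners $Q_\sigma$, where $\sigma$ is a triangle.
Near a corner, two of the $q^3$ chambers have at most one ray of double points, along which they are transverse.
The rays avoid the facets.
Their number and signs depend only on the values of $\chi_b$, $b\in\sigma$, on the two chambers.

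The facets, together with a meridian disk in each chamber, form a $2$-skeleton of $X_0$.
Pull back a regular neighborhood of it by $\psi$, and add handles of index at most $2$ for the remaining cells of $X/G$.
We get an oriented $5$-manifold $V$ with $\pi_1\partial V=\pi_1V=G$.
Each chamber determines an immersed $2$-sphere in $\partial V$ with trivial normal bundle, and attaching $3$-cells along these spheres gives $X/G$ up to homotopy.

\begin{lemma}\label{tubes}
After changing these spheres by homotopies in $V$, one can make them into disjoint embedded surfaces with trivial normal bundles by adding at most $|U|^{O(1)}\nu$ tubes to each.
The surfaces l,ift to $\tilde V$, and the bound does not depend on the choice of $\mu_0$.
\end{lemma}
\begin{proof}
The lifts of the spheres are indexed by $\Gamma$.
The signed count of double points is an element $\omega$ of the coinvariants $(\operatorname{Sym}^2\Z\Gamma)_G$.
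Let $\sigma$ be a triangle.
The group $U_\sigma$ commutes with the $U_b$ for $b\in\sigma$, and the corresponding $\chi_b$ vanish on it.
So the double points coming from $\sigma$ contribute a signed sum of expressions
\[
	\sum_{y\in U_\sigma}(\gamma uy)\cdot(\gamma u'y),\qquad u,u'\in\prod_{b\in\sigma}U_b,
\]
with at most $q^6$ of them for each coset $\gamma K_x$, where $x=Q_\sigma$.
By Corollary \ref{sums}(2) and \eqref{alllines}, each expression is a signed sum of $|U|^{O(1)}$ products $\gamma'\cdot\gamma''[U_b]$.
Here $b$ is a vertex with the same label as $\sigma$, and $\gamma'$ and $\gamma''U_b$ lie in $\gamma K_x$.

The belt sphere of the facet $\gamma''Q_b$ is embedded, framed, and null-homotopic in $V$.
It meets the spheres indexed by $\gamma''U_b$ once each, all with the same sign.
Taking the connected sum of the sphere $\gamma'$ with a parallel copy of it changes $\omega$ by $\pm\gamma'\cdot\gamma''[U_b]$.
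So we can make $\omega=0$.
A chamber lies in $O(\nu)$ of the cosets $\gamma K_x$, so each sphere then has at most $|U|^{O(1)}\nu$ double points.

The double points now fall into pairs of opposite sign, with both members of a pair lying on the same two lifts.
Join the members of each pair by an arc in one sheet, keeping the arcs disjoint, and tube the other sheet along this arc.
The resulting surfaces are oriented and lift to $\tilde V$.
Their homology classes and their signed numbers of double points are those of the spheres, so their normal bundles are trivial.
\end{proof}

Fill in each surface by a handlebody $Y_\gamma$ in which the meridians of the tubes bound disjoint disks, and attach $Y_\gamma\times D^2$ to $V$.
Call the result $N_1$, and let $\ell$ be the total number of tubes.
The meridians are null-homotopic in $V$, so attaching the disks adds a wedge of $2$-spheres.
Because the surfaces lift to $\tilde V$, the two sides of each disk cancel in the attaching map of the remaining $3$-cell.
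Hence
\[
	N_1\simeq X/G\vee{\textstyle\bigvee_\ell}S^2.
\]

Each chamber meets $\nu^2$ grids and each grid meets $q^2$ chambers.
We now fix $\mu_0=|U|^{O(1)}$ so large that $\nu^2/q^2$ exceeds the bound in Lemma \ref{tubes}.
By Hall's marriage theorem, we can assign to each tube its own grid, passing through its chamber.

Embed the grids disjointly in $N_1$ as follows.
The handle of a facet has the form $D^2\times D^3$.
All the operations above can be kept away from a smaller $D^2\times D^3$, in which we choose a point of $D^2\times0$ for each grid through that facet.
Realize the edges by disjoint arcs in the handlebodies.
Make each meridian disk meet exactly one arc, transversely and once, namely the arc of the grid assigned to its tube.
These embedded grids are homotopic to the original ones, since each $Y_\gamma$ is $\pi_1$-null in $N_1$.

Take a small copy of $D^2\times D^3$ at each vertex of a grid, and a copy of $(D^2\times I)\times D^2$ along each edge.
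The grid is bipartite, so we can parametrize the first factors compatibly.
The union is then $D^2\times H$, where $H$ is an orientable $3$-dimensional handlebody whose spine is the grid.
Its frontier in $N_1$ is $S^1\times H$.
Embed $H$ in $S^3=\partial D^4$, and \emph{replace $D^2\times H$ by $S^1\times D^4$}.
Do this for every grid.
For the grids not assigned to tubes, also attach a $2$-handle along the new circle $S^1$.
Let $N$ be the resulting compact $5$-manifold.

Attaching a $2$-cell to $S^1\times D^4$ makes it contractible, as does coning off the grid in $D^2\times H$.
So attaching $2$-cells to $N$ along the other $\ell$ circles gives the homotopy type of $N_1$ with all its grids coned off.
But these circles are already null-homotopic in $N$.
Each of them cobounds a punctured meridian disk with the meridian of a tube, and this meridian bounds a small disk in $\partial V$.
By \eqref{grids},
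\[
	N\vee{\textstyle\bigvee_\ell}S^2\simeq BG^+\vee{\textstyle\bigvee_\ell}S^2.
\]
Therefore $\pi_1N=G^+$, the homology of $\tilde N$ vanishes above degree $2$, and $H_2(\tilde N)\oplus(\Z G^+)^\ell\cong(\Z G^+)^\ell$.
By Kaplansky's theorem that integral group rings are stably finite \cite{kap}, $H_2(\tilde N)=0$.
So $N$ is aspherical, and Proposition \ref{growth} for $G^+$ completes the proof.\qed

\section{Proof of Theorem \ref{compact} in dimension six}\label{s:six}

Let $d=4$.
We will construct the boundary of the desired manifold up to bordism and then do surgery.
The complex $X$ is obtained from the union of the chambers by adding cells of dimension at most $2$, so
\[
	T:=H^4(G;\Z G)=H^4_c(X)=\Z\Gamma\Big/\sum_b\Z\Gamma[U_b].
\]
By Lemma \ref{small} and \eqref{alllines}, $p^sT=0$.

For a point $\gamma x\in X'$, let $A_{\gamma x}$ be the free $\Z/p^s$-module on the coset $\gamma K_x$, modulo the sums over all cosets $\gamma'U_b$ that it contains.
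These finite abelian groups are constant on open cells and map to the groups on their faces.
So they form a coefficient system $A$ on $X'$, and $H_0(X';A)=T$.
Let
\[
	Z=\Bigl(\bigsqcup_e e\times BA_e\Bigr)\Big/\!\sim
\]
be its homotopy colimit, where $e$ runs over the closed cells.
The projection $Z\to X'$ has a zero section, and $\Gamma$ acts on everything.

\begin{lemma}\label{framed}
There are a compact stably framed $5$-manifold $Y$ and a map
\[
	(Y,\partial Y)\to(Z/G,X'/G)
\]
with the following properties.
It lies over the union of the chambers, and it is a product over the interior of each of their faces.
Over the interior of $\gamma Q$, the fiber is an interval that maps to the loop $\gamma$.
\end{lemma}
\begin{proof}
In this proof, $e$ runs over the translates $\gamma Q_\sigma$, including the chambers, for which $\sigma=\emptyset$.
Write $K_\sigma$ for the group of a generic point of $Q_\sigma$.
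For $e$ of codimension $j$, we construct a framed $(j+1)$-manifold with corners $Y_e\to BA_e$.
Its faces are the $Y_{e'}$ with $e'\supsetneq e$, together with a free part of the boundary that maps to the base point.
The manifold $Y$ is then the quotient by $G$ of the union of the $e\times Y_e$.

For chambers, take the intervals in the statement.
Suppose the $Y_{e'}$ with $e'\supsetneq e$ have been chosen.
Since $Q$ is a manifold with corners, they fit together to form a framed $j$-manifold $\partial_e$, and $Y_e$ exists exactly when
\[
	[\partial_e]=0\quad\text{in}\quad\tilde\Omega^{fr}_j(BA_e)=\tilde\pi^s_j(BA_e).
\]
We make our choices invariant in the following sense.
Let $G_\sigma\subset\Gamma$ be the preimage of the product of the groups $U_\tau\subset\bar\Gamma$, over the simplices $\tau\supsetneq\sigma$ that are not vertices.
Adjacent simplices have different labels, so $G_\sigma\cap K_\sigma=1$, and $G_\sigma$ permutes the translates of $Q_\sigma$ freely.
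Also $G\subset G_\sigma\subset G_{\sigma'}$ for $\sigma'\subset\sigma$.
So we may choose one $Y_e$ in each $G_\sigma$-orbit and translate it.

It remains to check that $[\partial_e]=0$.
If $j=1$, this class is $\pm\gamma[U_b]=0\in A_e$.
Let $j\ge2$, and write $K_\sigma=K'\times U_\sigma$, where $K'$ contains $K_{\sigma'}$ for every proper face $\sigma'$ of $\sigma$.
Let $A'$ be the group defined like $A_e$, but using the coset $\gamma K'$.
By invariance, $\partial_e$ is the disjoint union of the translates by $\gamma U_\sigma\gamma^{-1}$ of one manifold $\partial'\to BA'$.
Right multiplication by $\Z U_\sigma$ gives homomorphisms $A'\to A_e$, and by \eqref{alllines} this factors through $\Lambda$.
Hence
\[
	[\partial_e]=\sum_{y\in U}\Psi(y),\qquad\text{where }\Psi(\lambda)=\lambda_*[\partial']\text{ for }\lambda\in\Lambda.
\]
The fifth differences of $\Psi$ factor through $\pi_j^s$ of the smash product of $BA'_+$ with five copies of $BA'$.
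This group is zero since $j\le4$.
So $[\partial_e]=0$ by Corollary \ref{sums}(1).
\end{proof}

Put $N=Y\times I$.
Map $\partial N$ to $Z/G$ by the given map on $Y\times0$ and through the zero section elsewhere.
The composition $\partial N\to X/G$ extends over $N$.
Cap product with $[\partial N]$ defines homomorphisms
\[
	\theta_1:H^4_c(X)\to H_1(Z),\qquad\theta_2:H^3_c(X)\to H_2(Z).
\]
Geometrically, these take the preimages of points and of $1$-cycles.

The obstruction to surgery will lie in the second homology of a fundamental group.
The next lemma uses the loop $\eta$ in each chamber to remove it.
One loop per chamber is enough because $\Lambda$ is so much smaller than $U$.

\begin{lemma}\label{pay}
One can attach finitely many free $G$-orbits of $2$-cells to $Z$ to get a complex $E$ for which $\theta_1:T\to H_1(E)$ is an isomorphism and $\theta_2:H^3_c(X)\to H_2(\pi_1E)$ is onto.
\end{lemma}
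\begin{proof}
Since $X$ is contractible and is obtained from $X'$ by attaching $2$-cells along the loops $\eta_\gamma=\gamma\eta$, these loops form a basis of $H_1(X')$, and $H_2(X')=0$.
The spectral sequence of $Z\to X'$ gives $H_1(Z)=H_1(X')\oplus T$ and an exact sequence
\[
	\bigoplus_eH_2(A_e)\to H_2(Z)\to H_1(X';A)\to0.
\]

\emph{Step 1: $\theta_2$ maps onto $H_1(X';A)$.}
Write $A=C/D$, where $C_{\gamma x}=\Z[\gamma K_x]$.
The chain complex with coefficients in $C$ is the direct sum of the chain complexes of the $\gamma Q'$.
The group $H_0(X';D)$ is generated by the elements $\gamma[U_b]$ placed at the centers of the facets $\gamma Q_b$.
Indeed, any generator $\gamma[U_b]$ can be moved there, since $\{x\mid U_b\subset K_x\}$ is connected.
Any generator $p^s\gamma$ can be moved to a point $\gamma x_i$, where it is a combination of generators of the first kind.

By the long exact sequence, each class in $H_1(X';A)$ is represented by a finite sum $\sum a_\gamma\otimes\gamma$ of the following kind.
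The chain $a_\gamma$ lies in $\gamma Q$, its boundary is supported at centers of facets, and the multiplicity at a center is the same for all chambers containing it.
Such a family of arcs is dual to a compactly supported $3$-cocycle on the union of the chambers.
This extends to $X$, and $\theta_2$ takes it to the given class.

\emph{Step 2: the cells.}
Let $\mathcal V\subset Q'$ consist of the points $x_i$ and the corners of $Q$ of codimension $4$.
It has $O(\nu)=|U|^{o(1)}$ elements.
The image of each $H_2(A_e)$ in $H_2(Z)$ is contained in that of some $H_2(A_{\gamma x})=\wedge^2A_{\gamma x}$ with $x\in\mathcal V$.
Let $B\subset U$ be a generating set for $\Lambda$ with $|B|\le|U|^{1/26}$, as in Corollary \ref{sums}(3).
For $x\in\mathcal V$, the group $K_x$ is a product of at most four lines and between one and eleven copies of $U$.
So $A_{\gamma x}$ has a generating list of length $q^4|B|^{11}$, which we choose $G$-equivariantly.
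There are at least $|U|/|B|^2$ disjoint translates of $B$ in $U$, and this exceeds $|\mathcal V|q^4|B|^{11}$.
So we can reserve a separate translate $B_{x,j}$ for each $x\in\mathcal V$ and each position $j$ in the list.

Let $\varsigma:\Gamma\to\bar\Gamma\to U$ be the sum of all the factors.
If $\varsigma(\gamma)\in B_{x,j}$, let $\xi_\gamma$ be the $j$-th generator of $A_{\gamma x}$.
Otherwise let $\xi_\gamma=0$.
The chambers $\gamma'\in\gamma K_x$ with $\varsigma(\gamma')\in B_{x,j}$ generate $A_{\gamma x}$, because they meet each coset of a factor $U$ in a translate of $B$.
Therefore
\begin{equation}\label{generate}
	\text{the classes $\xi_\gamma\wedge\gamma$ generate the image of $\textstyle\bigoplus_eH_2(A_e)$ in $H_2(Z)$.}
\end{equation}
View $\eta_\gamma$ and $\xi_\gamma$ as loops in $Z$ with a common base point in $\gamma Q$, joined to them by paths in $\gamma Q'$.
Form $E$ by attaching a $2$-cell along each $\eta_\gamma\xi_\gamma^{-1}$.

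\emph{Step 3: the conclusion.}
The attaching maps project to a basis of $H_1(X')$.
So $H_2(E)=H_2(Z)$ and $H_1(E)=T$, and $\theta_1$ is the identity up to sign.
The meridian disk of $\gamma Q$ is dual to $\eta_\gamma$, and $\theta_2$ takes the corresponding cocycle to the torus $\eta_\gamma\times\gamma$.
In $\pi_1E$ we have $\eta_\gamma=\xi_\gamma$, so this torus and $\xi_\gamma\wedge\gamma$ have the same image in $H_2(\pi_1E)$, up to sign.
The lemma follows from Step 1, \eqref{generate}, and the surjectivity of $H_2(E)\to H_2(\pi_1E)$.
\end{proof}

We can now do the surgery.
The map $Z\to X$ extends equivariantly over $E$, and $\pi_1(E/G)$ is finitely presented.
By framed surgeries, we make $\partial N$ connected and $\pi_1\partial N\to\pi_1(E/G)$ an isomorphism.
We add the traces to $N$; this does not change the maps in Lemma \ref{pay}.
By framed surgeries in the interior, we make $N\to X/G$ a $3$-connected map.
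Then $\tilde N$ is $2$-connected, and its boundary is connected and has fundamental group $\pi_1E$.

Poincar\'e duality gives $H^j(N;\Z G)=0$ for $j>4$, and
\[
	H^4(N;\Z G)\cong H_2(\tilde N,\partial\tilde N)\cong H_1(\partial\tilde N)\cong H_1(E).
\]
So, by Lemma \ref{pay}, $H^4(G;\Z G)\to H^4(N;\Z G)$ is an isomorphism.
The finite free chain complex of the pair $(X,\tilde N)$ thus has no homology below degree $4$ and no $\Z G$-cohomology above degree $4$.
It follows that $P=H_3(\tilde N)$ is stably free and is the only reduced homology of $\tilde N$.
It also follows that evaluation
\[
	H_3(\tilde N,\partial\tilde N)\cong H^3(N;\Z G)\to\operatorname{Hom}_{\Z G}(P,\Z G)
\]
is onto.
After boundary connected sums with $S^3\times D^3$, we may assume that $P$ is free.
Choose classes $\alpha_j\in H_3(\tilde N,\partial\tilde N)$ dual to a basis of $P$.

We are free to change the $\alpha_j$ by classes coming from $H^3(G;\Z G)$, since these vanish on $P$.
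By Lemma \ref{pay}, we can arrange that each $\partial\alpha_j$ maps to zero in $H_2(\pi_1\partial\tilde N)$.
Then $\partial\alpha_j$ is spherical, by Hopf's theorem.
All of $H_3(\tilde N)$ is spherical too, so $\alpha_j$ is represented by a map $(D^3,S^2)\to(N,\partial N)$.
As $\pi_1\partial N\to\pi_1N$ is onto, we can push the double points off the boundary and make these disks embedded and disjoint \cite[Chapter 4]{wall}.

Remove neighborhoods of the disks to get $N_0$.
They have codimension $3$, so $\pi_1N_0=G$.
The homology of $(\tilde N,\tilde N_0)$ is concentrated in degree $3$, and $P$ maps isomorphically onto it.
So $\tilde N_0$ is contractible, and Proposition \ref{growth} completes the proof.\qed

\section{Proof of Theorem \ref{main}}\label{s:closed}

Let $N$ and $G_k$ be given by Theorem \ref{compact}, and let $n=d+2$ be $5$ or $6$.
We will close $N$ up by reflections and check that the cycles of dimension $d>n/2$ survive.

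For a flag complex $B$, let $W_B$ be the right-angled Coxeter group and $C_B$ its commutator subgroup, which is residually a finite $p$-group.
Write $C_B(k)$ for the $k$-th term of the lower $p$-central series of $C_B$.
We use the following theorem of Avramidi, Okun and Schreve \cite[Sections 1.1 and 2.2]{aos3}.
If $B$ is the barycentric subdivision of the boundary of a $j$-simplex, then the skew field Betti numbers of $C_B$ over $\Fp$ vanish in degrees $i\ne j/2$.
Since these numbers are limits over cofinal chains of $p$-power index, this says that
\begin{equation}\label{tomei}
	\lim_k\frac{b_i(C_B(k);\Fp)}{[W_B:C_B(k)]}=0\qquad\text{for }i\ne j/2.
\end{equation}

Let $\partial$ be the barycentric subdivision of a triangulation of $\partial N$, with each vertex colored by the dimension of its simplex.
Let $\tilde\partial$ and $\partial_k$ be its lifts to $\tilde N$ and to $N_k=\tilde N/G_k$.
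Glue copies of $N$ indexed by $(\Z/2)^n$ along the dual cells, using the $j$-th generator for cells of color $j$.
This gives a closed aspherical $n$-manifold $M$, whose fundamental group has index $2^n$ in $\Pi=W_{\tilde\partial}\rtimes G$ \cite[Chapter 11]{davis}.

Let $\Pi_k\subset\pi_1M$ be the preimage of $C_{\partial_k}(k)$ under $\Pi\to W_{\partial_k}\rtimes G/G_k$.
These subgroups are normal, nested and of finite index.
Any finite full subcomplex of $\tilde\partial$ maps isomorphically onto a full subcomplex of $\partial_k$ for large $k$, so they form a chain.
The corresponding cover $M_k$ is a union of copies of $N_k$ indexed by $\bar W_k=W_{\partial_k}/C_{\partial_k}(k)$.

Start with the disjoint union of these copies, and make the gluings one color at a time, in increasing order.
At color $j$ we identify disjoint walls in pairs.
The wall at a vertex $v$ is made of copies of the dual cell of $v$, glued along the faces of smaller color.
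The nerve $B_v$ of these faces is the barycentric subdivision of the boundary of a $j$-simplex.
Since $W_{B_v}$ is a retract of $W_{\partial_k}$, the wall is a classifying space for $C_{B_v}(k)$.
By the Mayer--Vietoris sequence, the gluing lowers $b_d$ by at most the sum of the $d$-th Betti numbers of the walls.
Altogether,
\[
	\frac{b_d(M_k;\Fp)}{|\bar W_k|}\ \ge\ b_d(N_k;\Fp)-\sum_{v\in\partial_k}\frac{b_d(C_{B_v}(k);\Fp)}{[W_{B_v}:C_{B_v}(k)]}.
\]
The number of terms in the sum is proportional to $[G:G_k]$.
Since $j<n<2d$, the terms tend to zero uniformly by \eqref{tomei}.
The degree of $M_k\to M$ is $2^{-n}|\bar W_k|[G:G_k]$, so $b_d^{(2)}(\pi_1M;\Fp)\ge2^n\epsilon>0$.
This proves the theorem for $n=5$ and $n=6$.

Finally, take the product with a closed surface of genus two, and use the product of our chain with any chain in the surface group.
By the K\"unneth formula, this raises the dimension by two and the degree of linear growth by one.
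Repeating gives all $n\ge5$.\qed

\begin{remark}
The argument stops at dimension five because it needs codimension two.
Around an edge of a chamber, the link contains $K_{q,q}$.
This graph embeds in $S^3$, and what can go wrong there is knotting, which our extra $2$-cells correct.
A counterexample in dimension $3$ or $4$ would need cycles of codimension one, for which the corresponding links would have to lie in $S^2$.
\end{remark}

\end{document}
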